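# Global well-posedness of the energy-critical defocusing NLS on $\mathbb T^2\times M$ for every closed surface $M$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on $\mathbb T^2\times M$ is globally well-posed for arbitrary data in the energy space, where $M$ is any closed Riemannian surface. The equation is energy-critical. No assumption is made on the curvature, geodesic flow or spectrum of $M$.

## 1. Introduction

Let $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, let $M$ be a smooth closed Riemannian surface, and give $X=\mathbb T^2_x\times M_y$ the product metric. We study
$$(i\partial_t+\Delta)u=|u|^2u,\qquad u(0)=u_0. \tag{1.1}$$
Since $\dim X=4$, the equation is $H^1$-critical. Smooth solutions conserve $\|u\|_2$ and
$$\mathcal E(u)=\|u\|_2^2+\|\nabla u\|_2^2+\tfrac12\|u\|_4^4 .$$

**Theorem 1.** *Let $M$ be any smooth closed Riemannian surface.*

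*(a) For every $u_0\in C^\infty(X)$, (1.1) has a unique solution $u\in C^\infty(\mathbb R\times X)$.*

*(b) The solution map extends uniquely to a continuous map $\Phi:\mathbb R\times H^1(X)\to H^1(X)$. The maps $\Phi_t$ form a group. For each $u_0\in H^1$, the function $u(t)=\Phi_tu_0$ solves (1.1) and conserves mass and energy.*

*(c) For all $B,T>0$ there are $C,\gamma>0$ such that $\|\Phi_tu_0-\Phi_tv_0\|_2\le C\|u_0-v_0\|_2^\gamma$ whenever $|t|\le T$ and $\|u_0\|_{H^1},\|v_0\|_{H^1}\le B$.*

Well-posedness in $H^1$ is thus meant in the sense of unique continuous extension, as in [KV]. We do not claim unconditional uniqueness in $C_tH^1$.

**Previous results.** On compact manifolds, large-data global well-posedness of the energy-critical NLS was known on:

- $\mathbb T^3$ (Ionescu–Pausader [IP], after the small-data theory of [HTT]);
- rectangular three-tori (Strunk [S]);
- $\mathbb S^3$ (Pausader–Tzvetkov–Wang [PTW]);
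- tori of dimension four (Yue [Y]) and higher (Kwak [K]).

Small-data results were also known on three-dimensional Zoll manifolds [H], on $\mathbb T\times\mathbb S^2$ [HS], and on $\mathbb R\times\mathbb S^3$ [DZZ]. All of these use an explicit or arithmetically clustered spectrum. On a general closed four-manifold, the local theory of Burq–Gérard–Tzvetkov [BGT] requires data in $H^s$ with $s>3/2$. See [Z] for local results on products of spheres and tori.

**What is new.** For $M=\mathbb S^2$, even the small-data problem in $H^1$ was open. Deng, Zhang and Zhao [DZZ, §1] list it among the untreated energy-critical models that "appear to be the most difficult". Theorem 1 settles this case for large data, together with all other surfaces, including hyperbolic ones. To my knowledge, it is the first well-posedness theorem for an energy-critical power NLS on compact manifolds with an arbitrary metric factor. Part (a) is already new.

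**The method.** The starting point is Strunk's observation in [S, §4]. A concentrated wave does not refocus shortly after leaving its Euclidean time window, and this *extinction* can be proved from Weyl sums on a flat factor alone. The other factor may be arbitrary.

We run the whole critical theory in this way. As in Tzvetkov–Visciglia [TV], we regard $u$ as an $L^2(M)$-valued wave on the flat factor, where the estimates of Herr and Kwak [HK1, HK2] apply on logarithmically short time intervals. The obstacle is that $H^1(M)\not\subset L^\infty(M)$. Section 4 overcomes it with an endpoint estimate $H^1\to L^4_{t,x}L^\infty_y$ and an inverse theorem for that estimate. These use only the local geometry of $M$. In Section 6, extinction shows that each concentration of the nonlinear solution uses up a fixed amount of the initial energy.

We borrow Euclidean frames from [IP], interval counting from [B2], and iteration over logarithmic time steps from [HK1]. The use of weak limits in place of approximate solutions is in the spirit of [K, HK2].

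## 2. Notation and quoted results

Constants may depend on $M$. The letters $N\ge2$ and $K\ge4$ denote dyadic numbers. Fix an even $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-\frac12,\frac12]$. Set
$$\Pi_{\le N}=\varphi(\sqrt{-\Delta}/N),\qquad \Pi_2=\Pi_{\le2},\qquad \Pi_N=\Pi_{\le N}-\Pi_{\le N/2}\quad(N\ge4).$$
Put $\chi(\xi)=\varphi(\xi_1/2)\varphi(\xi_2/2)$ and $D=-i\nabla_x$. For a square $Q$, let $P_Q=1_Q(D)$. A function *has frequency $\le N$* if it lies in the spectral subspace $\{-\Delta\le N^2\}$.

For even $m$ in a bounded subset of $C_c^\infty(\mathbb R)$, the kernel of $m(\sqrt{-\Delta}/N)$ obeys the standard bound
$$O\big(N^4(1+Nd(p,p'))^{-10}\big). \tag{2.1}$$
This gives the Bernstein inequalities on $X$. Bernstein's inequalities on the two factors give, for $f$ of frequency $\le N$,
$$\|f(x,\cdot)\|_{L^\infty_y}\lesssim N\|f(x,\cdot)\|_{L^2_y},\qquad \|f\|_{L^\infty(X)}\lesssim N^{3/2}\|f\|_{L^4_xL^2_y}. \tag{2.2}$$
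On $I\times X$ we use the norms
$$S=L^4_{t,x}L^2_y,\qquad S'=L^{4/3}_{t,x}L^2_y,\qquad Z=L^4_{t,x}L^\infty_y .$$
We write $\|u\|_{S_1}=\|u\|_S+\|\nabla u\|_S$, and define $S_1'$ likewise. Note that $\|\nabla_yu\|_{L^2_y}=\|\sqrt{-\Delta_y}\,u\|_{L^2_y}$, and that $\sqrt{-\Delta_y}$ and $\nabla_x$ commute with $\Delta$.

We quote four theorems. In the first two, $\phi\in L^2(\mathbb T^2)$ has Fourier support in a finite set $\Sigma$ with $\#\Sigma\ge2$.

**Theorem A** (Herr–Kwak [HK1]). $\|e^{it\Delta_x}\phi\|_{L^4([0,1/\log\#\Sigma]\times\mathbb T^2)}\lesssim\|\phi\|_2$.

**Theorem B** (Herr–Kwak [HK2, Theorem 1.4]). *For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $\|\phi\|_2\le1$ and $\|e^{it\Delta_x}\phi\|_{L^4([0,\delta/\log\#\Sigma]\times\mathbb T^2)}\ge\varepsilon$, then for some $L\ge1$, $\xi\in\mathbb Z^2$ and $(t_1,x_1)\in\mathbb R\times\mathbb T^2$,*
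$$\big|\chi((D-\xi)/L)\,e^{it_1\Delta_x}\phi(x_1)\big|\ge\delta L .$$

In [HK2] the conclusion is phrased as correlation with a translated and boosted Littlewood–Paley kernel. The shape of the cutoff is immaterial. For bounded $L$, either version says that a Fourier coefficient is large. For large $L$, approximate the cutoff in $L^2$ by some $m\in C_c^\infty$, write $m=m\,\chi(\cdot/C)$, and use that $m((D-\xi)/L)$ is bounded on $L^\infty$.

**Theorem C** (Du–Zhang [DZ], the fractal $L^2$ estimate with $n=4$, $\alpha=3$). *Let $\Gamma\subset B(0,R)\subset\mathbb R^{1+4}$ be a union of lattice unit cubes, with at most $\gamma r^3$ cubes in each ball of radius $r\ge1$. If $\hat f$ is supported in the unit ball of $\mathbb R^4$, then*
$$\|e^{it\Delta}f\|_{L^2(\Gamma)}\lesssim_\varepsilon\gamma^{1/5}R^{3/10+\varepsilon}\|f\|_2 .$$

**Theorem D** (Ryckman–Visan [RV]). *Let $U_0\in\dot H^1(\mathbb R^4)$ with $\|\nabla U_0\|_2^2\le E$. The defocusing cubic NLS on $\mathbb R^4$ has a solution $U\in C(\mathbb R;\dot H^1)$ with datum $U_0$ and $\|U\|_{L^6(\mathbb R^5)}+\|\nabla U\|_{L^3(\mathbb R^5)}\le C(E)$. Moreover $U^\flat(s):=e^{-is\Delta}U(s)$ has a limit $U^\flat(-\infty)$ in $\dot H^1$.*

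This solution is unique in $C_s\dot H^1$. Indeed, for two solutions $U,V$, the function $|U|^2+|V|^2$ is locally in time the sum of a bounded function and a function small in $L^\infty_sL^2$. The endpoint Strichartz estimate [KT] then gives $U-V=0$.

For $s_0\in[-\infty,\infty)$ and any interval $J$ with left endpoint $s_0$, we have
$$\|U\|_{L^6(\mathbb R^5)}\lesssim_E\|\nabla U^\flat(s_0)\|_2,\qquad \|e^{is\Delta}U^\flat(s_0)\|_{L^6(J\times\mathbb R^4)}\lesssim_E\|U\|_{L^6(J\times\mathbb R^4)}. \tag{2.3}$$
The first bound combines Theorem D with small-data theory. The second holds because the Duhamel term is $O(\|U\|_{L^6(J\times\mathbb R^4)}^2\|\nabla U\|_{L^3})$ in $L^6$.

Let $(e_j)$ be an orthonormal eigenbasis of $\Delta_y$. For $f=\sum_jf_j(x)e_j(y)$,
$$\|e^{it\Delta}f(x,\cdot)\|_{L^2_y}^2=\sum_j|e^{it\Delta_x}f_j(x)|^2. \tag{2.4}$$
The eigenvalues of $M$ do not appear here. Let $Q$ be a square of side $O(K)$, and let $|I|\log K\lesssim1$. Theorem A and Minkowski's inequality give
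$$\|e^{it\Delta}P_Qf\|_{S(I)}\lesssim\|f\|_2. \tag{2.5}$$
If $(i\partial_t+\Delta)P_Qw=P_Q(H_1+H_2)$ on $I\ni t_0$, then duality and the Christ–Kiselev lemma [CK] give
$$\|P_Qw\|_{L^\infty_tL^2\cap S}\lesssim\|P_Qw(t_0)\|_2+\|H_1\|_{S'}+\|P_QH_2\|_{L^1_tL^2}. \tag{2.6}$$

## 3. Extinction on the flat factor

For $\omega_1,\omega_2\in C_c^\infty(\mathbb R)$, put
$$\psi_N(t,x)=N^{-1}\sum_{k\in\mathbb Z^2}\omega_1(k_1/N)\,\omega_2(k_2/N)\,e^{i(k\cdot x-t|k|^2)} .$$

**Lemma 2.** *Uniformly for $\omega_1,\omega_2$ in bounded subsets of $C_c^\infty$, for all intervals $I$ and all $\sigma>0$,*
$$\|\psi_N(t)\|_\infty\lesssim N\big((N^2|t|)^{-1}+|t|\big), \tag{3.1}$$
$$\int_{I\times\mathbb T^2}|\psi_N|^4\,1_{\{|\psi_N|\le\sigma N\}}\lesssim\sigma^{1/2}+|I|\log N. \tag{3.2}$$

*Proof.* By Dirichlet's lemma, $t/2\pi=a/q+\beta$ with $(a,q)=1$, $1\le q\le N$ and $|\beta|\le1/(qN)$. The smooth Weyl sum bound (see [B1, Lemma 3.18]) estimates each one-dimensional sum by $CN(q(1+N^2|\beta|))^{-1/2}$. Hence
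$$\|\psi_N(t)\|_\infty\lesssim\frac N{q(1+N^2|\beta|)} .$$
If $a=0$, then $q=1$ and $\beta=t/2\pi$. Otherwise $|t|\gtrsim1/q$. This proves (3.1), as in [S].

Since $\|\psi_N(t)\|_2\lesssim1$, the arc around $a/q$ contributes to (3.2) at most a constant times
$$N^2\int_{\mathbb R}\min\Big(\sigma,\frac1{q(1+N^2|\beta|)}\Big)^2d\beta\lesssim\min\big(\sigma^{1/2}q^{-3/2},\,q^{-2}\big).$$
Fractions with $q\in[q_0,2q_0)$ are $(2q_0)^{-2}$-separated, and their arcs have length $O(q_0^{-2})$. So $O(1+q_0^2|I|)$ of these arcs meet $I$, and together they contribute $O(\sigma^{1/2}q_0^{-3/2}+|I|)$. Sum over dyadic $q_0\le N$. ∎

## 4. An endpoint Strichartz estimate and its inverse

We first show that a wave cannot saturate Bernstein's inequality in $y$ throughout a large region of $(t,x)$.

**Lemma 3.** *Let $R\ge1$, and let $v\in C_c^\infty(\mathbb R_t\times\mathbb R^2_x\times\mathbb R^2_y)$ be supported in $B(0,4R)$. Then*
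$$\|v\|_{L^2_{t,x}L^\infty_y}\lesssim R^{-1/12}\big(\|v\|_{L^2_tH^2}+R\|(i\partial_t+\Delta)v\|_{L^2}\big).$$

*Proof.* Let $h=e^{it\Delta}f$ with $\hat f$ supported in the unit ball. Above each lattice unit cube in $(t,x)$, consider the lattice unit cubes of $\mathbb R^5$ that meet $B(0,4R)$, and select one on which $\sup|h|$ is largest. The union $\Gamma$ of the selected cubes has $O(r^3)$ cubes in each ball of radius $r$. Sobolev embedding on each cube and Theorem C give
$$\|1_{B(0,4R)}h\|_{L^2_{t,x}L^\infty_y}\lesssim\sum_{|\alpha|\le3}\|\partial_{t,x,y}^\alpha h\|_{L^2(\Gamma)}\lesssim R^{1/3}\|f\|_2 .$$
By parabolic rescaling, the bound becomes $\rho^{2/3}R^{1/3}\|f\|_2$ when $\hat f$ is supported in $B(0,\rho)$, $\rho\ge1$.

Split $v=v_{\le\rho}+v_{>\rho}$ in spatial frequency. Duhamel's formula from $t=-\infty$ and Minkowski's inequality give
$$\|1_{B(0,4R)}v_{\le\rho}\|_{L^2_{t,x}L^\infty_y}\lesssim\rho^{2/3}R^{1/3}R^{1/2}\|(i\partial_t+\Delta)v\|_{L^2}.$$
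The embedding $H^{4/3}(\mathbb R^2)\subset L^\infty$ gives $\|v_{>\rho}\|_{L^2_{t,x}L^\infty_y}\lesssim\rho^{-2/3}\|v\|_{L^2_tH^2}$. Take $\rho=R^{1/8}$. ∎

**Proposition 4.** *Let $1\le L\le N$ and $|I|\log N\lesssim1$. Let $f$ have frequency $\le N$. Let $g\in L^2(X)$ have $x$-frequencies in $\xi+[-2L,2L]^2$, where $\xi\in\mathbb Z^2$ and $|\xi|\lesssim N$. Then*
$$\Big\|\,\|e^{it\Delta}f\|_{L^\infty_y}\,\|e^{it\Delta}g\|_{L^2_y}\Big\|_{L^2(I\times\mathbb T^2)}\lesssim(L/N)^{1/24}N\|f\|_2\|g\|_2 .$$

*Proof.* For bounded $N$, use (2.2) and (2.5). So assume $N$ is large. Put $R=(N/L)^{1/2}\le N^{1/2}$, $u=e^{it\Delta}f$, and
$$F=\|u\|_{L^\infty_y},\qquad G=\sum_{|\alpha|+j\le2}N^{-|\alpha|-j}\|\partial_x^\alpha u\|_{H^j_y}.$$
Cover $I\times[0,2\pi]^2$ by a grid of boxes $B$ of dimensions $RN^{-2}\times RN^{-1}\times RN^{-1}$. Their doubles lie over a time interval $I^*$ with $|I^*|\log N\lesssim1$. We claim that
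$$\int_BF^2\lesssim R^{-1/6}N^2\int_{2B}G^2. \tag{4.1}$$

Cover $M$ by discs $\mathcal D_i$ of radius $R/N$ whose doubles have bounded overlap. On $2B\times2\mathcal D_i$, use centred normal coordinates and dilate space by $N$ and time by $N^2$. Then $u$ becomes a function $\tilde u$ with
$$|(i\partial_t+\Delta_{\mathbb R^4})\tilde u|\lesssim(R/N)\big(|\nabla^2\tilde u|+|\nabla\tilde u|\big).$$
Here $R/N\le R^{-1}$. Apply Lemma 3 to $\tilde u$ times a smooth cutoff at scale $R$ in all five variables. Each derivative falling on the cutoff gains $R^{-1}$. Undoing the dilation, we get
$$\int_B\sup_{\mathcal D_i}|u|^2\lesssim R^{-1/6}N^2\sum_{|\alpha|+j\le2}N^{-2|\alpha|-2j}\int_{2B\times2\mathcal D_i}|\partial_x^\alpha\nabla_y^ju|^2 .$$
Summing over $i$ proves (4.1).

Now let $H=e^{-i(\xi\cdot x-t|\xi|^2)}e^{it\Delta_x}g$, so that $\|H\|_{L^2_y}=\|e^{it\Delta}g\|_{L^2_y}$. Put
$$W=\|H\|_{L^2_y}+RN^{-2}\|\partial_tH\|_{L^2_y}+RN^{-1}\|\nabla_xH\|_{L^2_y}.$$
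On the Fourier support of $g$, the symbols $RN^{-2}(|k|^2-|\xi|^2)$ and $RN^{-1}(k-\xi)$ are $O(RL/N)=O(1)$. Thus (2.5) gives $\|W\|_4\lesssim\|g\|_2$ on $I^*\times\mathbb T^2$. It also gives $\|G\|_4\lesssim\|f\|_2$ there.

The embedding $W^{1,4}\subset L^\infty$ in three dimensions gives $\sup_B\|H\|_{L^2_y}\lesssim|B|^{-1/4}\|W\|_{L^4(B)}$. By (4.1) and Cauchy–Schwarz,
$$\int_{I\times\mathbb T^2}F^2\|H\|_{L^2_y}^2\lesssim R^{-1/6}N^2\sum_B\|W\|_{L^4(B)}^2\|G\|_{L^4(2B)}^2\lesssim R^{-1/6}N^2\|f\|_2^2\|g\|_2^2 .\qquad∎$$

**Proposition 5.** *Let $|I|\log K\le1$ and $F_N=\|e^{it\Delta}\Pi_N\Pi_{\le K}f\|_{L^\infty_y}$. Then*
$$\|e^{it\Delta}\Pi_{\le K}f\|_{Z(I)}^4\lesssim\|f\|_{H^1}^2\sup_N\|F_N\|_{L^4(I\times\mathbb T^2)}^2\lesssim\|f\|_{H^1}^4 .$$

*Proof.* Only $N\le2K$ occur. Let $c_N=N\|\Pi_Nf\|_2$, so that $\sum c_N^2\lesssim\|f\|_{H^1}^2$. By (2.2), (2.5) and Proposition 4,
$$\|F_N\|_4\lesssim c_N,\qquad\|F_NF_L\|_2\lesssim(L/N)^{1/24}c_Nc_L\quad(L\le N).$$
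Expand $\int(\sum F_N)^4$. In each term, pair the highest frequency $N$ with the lowest frequency $L$, and put the two other factors in $L^4$. The total is at most a constant times
$$\sup_N\|F_N\|_4^2\sum_{L\le N}\big(1+\log(N/L)\big)^2(L/N)^{1/24}c_Nc_L .$$
Schur's test finishes the proof. ∎

**Proposition 6.** *For each $\varepsilon>0$ there is $c>0$ with the following property. Suppose that*
$$\|f\|_{H^1}\le1,\qquad|I|\log K\le c,\qquad\|e^{it\Delta}\Pi_{\le K}f\|_{Z(I)}\ge\varepsilon .$$
*Then there are $N\le2K$, $p\in X$ and an interval $J\subset I$ of length $cN^{-2}$ such that*
$$\|e^{it\Delta}f\|_{L^2(B(p,\,1/(cN)))}\ge cN^{-1}\qquad\text{for all }t\in J. \tag{4.2}$$

*Proof.* Implicit constants may depend on $\varepsilon$, but not on $c$. Integrals are over $I\times\mathbb T^2$.

*Step 1: a scalar wave.* By Proposition 5, some $F=F_N$ has $\|F\|_4\sim1$. Write $\Pi_N\Pi_{\le K}f=\sum h_j(x)e_j(y)$. Then $\sum\|h_j\|_2^2\lesssim N^{-2}$, and $F\lesssim N$ by Bernstein's inequality. Consider the nonnegative finite-rank Hermitian form
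$$\mathcal Q(\phi)=\int F^2\,|e^{it\Delta_x}\chi(D/N)\phi|^2,\qquad\phi\in L^2(\mathbb T^2).$$
By (2.2) and (2.4), $1\lesssim\int F^4\lesssim N^2\sum_j\mathcal Q(h_j)$. So the largest eigenvalue $\mu$ of $\mathcal Q$ satisfies $\mu\gtrsim1$.

Let $\phi$ be a corresponding unit eigenvector. Hölder's inequality gives $\|e^{it\Delta_x}\chi(D/N)\phi\|_4\gtrsim1$. For small $c$, Theorem B applies to $\chi(D/N)\phi$ after a time translation. It gives $|\langle\phi,b\rangle|\gtrsim1$, where
$$b(x)=L^{-1}\sum_k\chi((k-\xi)/L)\,\chi(k/N)\,e^{i(k\cdot(x-x_1)+t_1|k|^2)} .$$
Put $\psi=e^{it\Delta_x}\chi(D/N)b$. Since $\mathcal Q\ge0$,
$$\int F^2|\psi|^2=\mathcal Q(b)\ge\mu|\langle\phi,b\rangle|^2\gtrsim1. \tag{4.3}$$

*Step 2: the scale is $N$.* We have $1\lesssim\|b\|_2\lesssim\min(1,N/L)$, so $L\lesssim N$. If $L\le N$, then $|\xi|\lesssim N$ because $b\neq0$. Proposition 4, with $g=\psi(0)$ independent of $y$, then bounds the left side of (4.3) by $C(L/N)^{1/12}$. Hence $L\sim N$. It follows that $\psi$ is a space-time translate of a function $\psi_N$ from Lemma 2, with $\omega_1,\omega_2$ in a bounded set depending only on $\varepsilon$.

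*Step 3: concentration.* By Hölder's inequality and (3.2), the region $|\psi|\le\sigma N$ contributes $O((\sigma^{1/2}+c)^{1/2})$ to (4.3). Fix $\sigma=\sigma(\varepsilon)$ small. For small $c$ we obtain
$$1\lesssim\int F^2|\psi|^21_{\{|\psi|>\sigma N\}}\le\|F\|_\infty^2(\sigma N)^{-2}\|\psi\|_4^4\lesssim N^{-2}\|F\|_\infty^2 .$$
Also, (4.3), $F\lesssim N$ and $\|\psi(t)\|_2\lesssim1$ give $|I|\gtrsim N^{-2}$.

Thus $w=e^{it\Delta}\Pi_N\Pi_{\le K}f$ satisfies $|w(t_*,p)|\gtrsim N$ for some $(t_*,p)\in I\times X$. As $|\partial_tw|\lesssim N^3$, this persists on a subinterval of $I$ of length $\gtrsim N^{-2}$. There, (2.1) and $\|e^{it\Delta}f\|_{L^4(X)}\lesssim1$ give, for any $\rho\ge1$,
$$N\lesssim|w(t,p)|\lesssim N^2\|e^{it\Delta}f\|_{L^2(B(p,\rho/N))}+N\rho^{-7}.$$
Choose $\rho$ large and then decrease $c$. ∎

## 5. Nonlinear estimates on logarithmic time intervals

In Sections 5 and 6, all solutions on $X$ are smooth. Suppose $|I|\le1$ and $\sup_I\|u\|_{H^2}\le\Lambda$, with $\Lambda\ge1$. Since $H^2\subset W^{1,4}\cap L^r$ for all $r<\infty$, we have $\|\Delta(|u|^2u)\|_{32/17}\lesssim\Lambda^3$. Bernstein's inequality gives $\|\Pi_N(|u|^2u)\|_2\lesssim N^{-15/8}\Lambda^3$.

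Split $I$ into $O(\log N)$ pieces to apply (2.5), and use Duhamel's formula. This yields
$$\|\Pi_Nu\|_S+N^{-1}\|\nabla\Pi_Nu\|_S\lesssim(\log N)^{1/4}N^{-15/8}\Lambda^3\lesssim N^{-7/4}\Lambda^3 .$$
By (2.2) and summation in $N$,
$$\|u\|_{L^4_tL^\infty_{x,y}}\lesssim\Lambda^3,\qquad\|(1-\Pi_{\le K})u\|_{L^4_tL^\infty_{x,y}\cap S_1}\lesssim K^{-1/4}\Lambda^3. \tag{5.1}$$

Call a solution **$K$-regular on $I$** if $|I|\log K\le1$ and $\sup_I\|u\|_{H^2}\le K^{1/100}$. For such a solution the second bound in (5.1) is $O(K^{-1/5})$.

**Lemma 7.** *For each $E$ there is $\eta=\eta(E)>0$ with the following property. If $u$ is $K$-regular on $I=[t_0,t_1]$, $\mathcal E(u)\le E$ and $\|u\|_{Z(I)}\le\eta$, then*
$$\|u\|_{S_1(I)}\lesssim_E1,\qquad\|u-e^{i(t-t_0)\Delta}\Pi_{\le K}u(t_0)\|_{Z(I)}\le\eta/4+CK^{-1/5}.$$
*If instead $\|u\|_{Z(I)}\le A$, then $\|u\|_{S_1(I)}+\||u|^2u\|_{S_1'(I)}\le C(A,E)$.*

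*Proof.* By (2.5), its dual, Proposition 5 and the Christ–Kiselev lemma,
$$\Big\|\Pi_{\le K}\int_{t_0}^te^{i(t-s)\Delta}H(s)\,ds\Big\|_{S_1\cap Z}\lesssim\|H\|_{S_1'} .$$
Hölder's inequality gives $\||u|^2u\|_{S_1'}\lesssim\|u\|_Z^2\|u\|_{S_1}$. With (5.1), we get
$$\|u\|_{S_1}\lesssim E^{1/2}+1+\eta^2\|u\|_{S_1}.$$
For small $\eta$, this bounds $\|u\|_{S_1}$. The projected Duhamel term then has $Z$-norm at most $C(E)\eta^2\le\eta/4$, and (5.1) handles the high frequencies. The last claim follows by subdividing $I$. ∎

**Lemma 8.** *Let $u,v$ be $K$-regular on $I=[t_0,t_1]$, with $Z(I)$-norms at most $A$. Then for $t\in I$,*
$$\|u(t)-v(t)\|_2\le C(A)\|u(t_0)-v(t_0)\|_2,\qquad\|\partial_tu(t)\|_2\le C(A)\|\partial_tu(t_0)\|_2 .$$

*Proof.* The difference $w=u-v$ solves
$$(i\partial_t+\Delta)w=V_1w+V_2\bar w,\qquad V_1=|u|^2+|v|^2,\quad V_2=uv.$$
Define $V_i^{\rm lo}$ by replacing $u,v$ with $\Pi_{\le K}u,\Pi_{\le K}v$. By (5.1),
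$$\|V_i-V_i^{\rm lo}\|_{L^1_tL^\infty_{x,y}}\lesssim1,\qquad\|V_i^{\rm lo}\|_{L^2_{t,x}L^\infty_y}\lesssim(1+A)^2.$$
Divide $I$ into $C(A)$ intervals on which these norms are at most a small constant $\epsilon$.

Tile $\mathbb Z^2$ by squares $Q$ of side $K$. On one subinterval, with left endpoint $t'$, put
$$Y^2=\sum_Q\|P_Qw\|_{L^\infty_tL^2\cap S}^2.$$
This is finite because $w$ is smooth. The $x$-frequencies of $V_i^{\rm lo}$ are $O(K)$. So $P_Q(V_1^{\rm lo}w+V_2^{\rm lo}\bar w)$ involves only the $O(1)$ pieces $P_{Q'}w$ with $Q'$ within distance $O(K)$ of $\pm Q$. Square-summing (2.6) gives
$$Y\lesssim\|w(t')\|_2+\epsilon Y+\epsilon\|w\|_{L^\infty_tL^2}.$$
Since $\|w\|_{L^\infty_tL^2}\le Y$, the last two terms can be absorbed. Iteration proves the first claim. For the second, take $v=u(\cdot+h)$ on $[t_0,t_1-h]$, divide by $h$, and let $h\downarrow0$. ∎

## 6. The a priori bound

**Theorem 9.** *For each $E$ there are $A,c_0,K_0>0$ with the following property. If $K\ge K_0$, $u$ is $K$-regular on $I$, $\mathcal E(u)\le E$ and $|I|\log K\le c_0$, then $\|u\|_{Z(I)}\le A$.*

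Take $\eta$ from Lemma 7. Let $m$ be a positive integer and $A=m^{1/4}\eta$. Suppose that no $c_0,K_0$ work for this $A$. After translating and shortening the intervals, we obtain $K_n$-regular solutions $u_n$ on $I_n=[0,T_n]$ with
$$\mathcal E(u_n)\le E,\qquad K_n\to\infty,\qquad T_n\log K_n\to0,\qquad\|u_n\|_{Z(I_n)}=A .$$
We will show that $m\le C(E)$, which proves the theorem. We pass to subsequences freely.

### 6.1. Frames and limits

A *frame* is a sequence $(N_n,t_n,p_n)$ with $N_n\to\infty$, $N_n\le2K_n$, $t_n\in I_n$, $p_n=(x_n,y_n)\in X$ and $\liminf N_n^2T_n>0$. Identify $T_{p_n}X$ with $\mathbb R^2_{z'}\times\mathbb R^2_{z''}$ by choosing an orthonormal basis of $T_{y_n}M$. Let $r_0$ be smaller than the injectivity radius of $X$, and set
$$R_nh(z)=N_n^{-1}h\big(\exp_{p_n}(z/N_n)\big),\qquad|z|<r_0N_n .$$
The rescaled metrics converge locally smoothly to the Euclidean metric. If $h_n$ is bounded in $H^1(X)$, a subsequence of $R_nh_n$ converges weakly in $H^1_{\rm loc}$ and strongly in $L^3_{\rm loc}$. The limit lies in $\dot H^1(\mathbb R^4)=\{\phi\in L^4:\nabla\phi\in L^2\}$, and we denote it by $\lim R_nh_n$.

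Suppose $h_n(t)$ are $H^1$-bounded solutions of the linear or the nonlinear equation. Then the $s$-derivatives of $R_nh_n(t_n+s/N_n^2)$ are bounded in $H^{-1}_{\rm loc}$, so these functions are equicontinuous in $L^3_{\rm loc}$. By Arzelà–Ascoli, a subsequence converges in $L^3_{\rm loc}$, locally uniformly in $s$. The limit lies in $L^\infty_s\dot H^1$ and solves the corresponding Euclidean equation in distributions. In the linear case it is therefore $e^{is\Delta}\lim R_nh_n(t_n)$.

Let $U$ be the limit obtained from $u_n$. It is defined on the limit of the intervals $N_n^2(I_n-t_n)$, and $\|\nabla U(s)\|_2^2\le E$. The norms $\|u\|_Z$ and $\|\nabla u\|_S$ are scale invariant. Lemma 7 and lower semicontinuity give
$$U\in L^4_{s,z'}L^\infty_{z''},\qquad\nabla U\in L^4_{s,z'}L^2_{z''},$$
so $\nabla(|U|^2U)\in L^{4/3}_{s,z'}L^2_{z''}$. The dual of the $L^4$ Strichartz estimate on $\mathbb R^2$, with values in $L^2_{z''}$, now shows that $U\in C_s\dot H^1$. Hence $U$ is the restriction of a global solution from Theorem D, which we also call $U$.

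We use the following test functions. For $\kappa\in C_c^\infty(\mathbb R^2)$ and $\psi_N$ as in Section 3, put
$$g_n(x,y)=\psi_{N_n}(0,x-x_n)\cdot N_n\kappa(N_n\exp_{y_n}^{-1}y).$$
By Poisson summation, $g_n=N_n^2\,g(N_n\exp_{p_n}^{-1}\cdot)\,1_{B(p_n,r_0)}+o_{L^2}(1)$, where
$$g(z)=\kappa(z'')\int\omega_1(\xi_1)\omega_2(\xi_2)e^{i\xi\cdot z'}d\xi .$$
Such functions $g$ span a dense subspace of $L^2(\mathbb R^4)$. Because $e^{it\Delta_y}$ is unitary,
$$\|e^{it\Delta}g_n(x,\cdot)\|_{L^2_y}\lesssim_g|\psi_{N_n}(t,x-x_n)|. \tag{6.1}$$
This is how extinction on the flat factor enters the next two lemmas.

**Lemma 10.** *Let $0\le\tau_n\le t_n$ and $N_n^2(\tau_n-t_n)\to s_0\in[-\infty,0]$. Then*
$$\lim R_ne^{i(t_n-\tau_n)\Delta}u_n(\tau_n)=U^\flat(s_0).$$

*Proof.* If $s_0$ is finite, equicontinuity gives $\lim R_nu_n(\tau_n)=U(s_0)$. The claim then follows from the convergence of linear solutions.

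Let $s_0=-\infty$, and let $\phi$ be any subsequential limit of the left side. Fix $T\ge1$ and put $\tau_n'=t_n-TN_n^{-2}$. By Duhamel's formula,
$$d_n:=e^{i(t_n-\tau_n')\Delta}u_n(\tau_n')-e^{i(t_n-\tau_n)\Delta}u_n(\tau_n)=-i\int_{\tau_n}^{\tau_n'}e^{i(t_n-t)\Delta}|u_n|^2u_n\,dt .$$
By the finite case, $\lim R_nd_n=U^\flat(-T)-\phi$. Lemma 7 and (6.1) give
$$|\langle\partial_{x_1}d_n,g_n\rangle|\lesssim_{A,E,g}\|\psi_{N_n}\|_{L^4([-T_n,-TN_n^{-2}]\times\mathbb T^2)} .$$
On this interval, (3.1) gives $|\psi_{N_n}|\lesssim(T^{-1}+T_n)N_n$. By (3.2), the fourth power of the norm on the right is
$$O\big((T^{-1}+T_n)^{1/2}+T_n\log N_n\big).$$
Letting $n\to\infty$ yields
$$|\langle\partial_{z_1}(U^\flat(-T)-\phi),g\rangle|\lesssim_{A,E,g}T^{-1/8}.$$
Now let $T\to\infty$. By density, $\partial_{z_1}(U^\flat(-\infty)-\phi)=0$. A function in $L^4(\mathbb R^4)$ that is independent of $z_1$ vanishes. ∎

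Two frames are *orthogonal* if
$$|\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_nd(p_n,p_n')\to\infty,$$
and *equivalent* if this quantity stays bounded.

**Lemma 11.** *For finitely many pairwise orthogonal frames, indexed by $\alpha$, the profiles $\phi^\alpha=\lim R_n^\alpha e^{it_n^\alpha\Delta}u_n(0)$ satisfy $\sum_\alpha\|\nabla\phi^\alpha\|_2^2\le E$.*

*Proof.* Given a frame and $\theta\in C_c^\infty(\mathbb R^4)$, let $\theta_n$ be the function supported near $p_n$ with $R_n\theta_n=\theta$. Put $\Theta_n=e^{-it_n\Delta}\theta_n$. If $\phi$ is the profile in this frame, then
$$\langle\nabla u_n(0),\nabla\Theta_n\rangle\to\langle\nabla\phi,\nabla\theta\rangle,\qquad\|\nabla\Theta_n\|_2\to\|\nabla\theta\|_2 .$$
We claim that for two orthogonal frames,
$$\langle\nabla\Theta_n,\nabla\Theta_n'\rangle=-\langle e^{i(t_n'-t_n)\Delta}\theta_n,\Delta\theta_n'\rangle\to0 .$$
This expression is $O(N_n'/N_n)$, and by symmetry it is $O(N_n/N_n')$. So we may assume $N_n\sim N_n'$. It then suffices to show that $e^{i(t_n'-t_n)\Delta}N_n\theta_n\to0$ in $L^2(B(p_n',C/N_n))$ for every $C$.

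Suppose first that $N_n^2|t_n-t_n'|\to\infty$. By density and unitarity, we may replace $N_n\theta_n$ by a test function $g_n$. By (6.1), the norm in question is then $O(N_n^{-1}\|\psi_{N_n}(t_n'-t_n)\|_\infty)$. This tends to zero by (3.1), since $|t_n-t_n'|\le T_n\to0$.

Otherwise $|t_n-t_n'|\lesssim N_n^{-2}$, and $r_n=d(p_n,p_n')$ satisfies $N_nr_n\to\infty$. Choose $\zeta_n\ge0$ supported in $B(p_n',r_n/2)$ and equal to $1$ on $B(p_n',r_n/4)$, with $|\nabla\zeta_n|\lesssim1/r_n$. For large $n$, the quantity $\int\zeta_n|e^{it\Delta}N_n\theta_n|^2$ vanishes at $t=0$ and has derivative $O(N_n/r_n)$. At $t=t_n'-t_n$ it is therefore $O(1/(N_nr_n))\to0$. This proves the claim.

Expanding $0\le\|\nabla(u_n(0)-\sum_\alpha\Theta_n^\alpha)\|_2^2$ now gives
$$\sum_\alpha\big(2\operatorname{Re}\langle\nabla\phi^\alpha,\nabla\theta^\alpha\rangle-\|\nabla\theta^\alpha\|_2^2\big)\le E.$$
Let $\theta^\alpha\to\phi^\alpha$ in $\dot H^1$. ∎

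### 6.2. Proof of Theorem 9

In this subsection, constants depend on $E$ but not on $m$.

Divide $I_n$ into consecutive intervals $I_n^1,\dots,I_n^m$ with $\|u_n\|_{Z(I_n^j)}=\eta$. Let $\tau_n^j$ be the left endpoint of $I_n^j$. By Lemma 7, for large $n$,
$$\|e^{i(t-\tau_n^j)\Delta}\Pi_{\le K_n}u_n(\tau_n^j)\|_{Z(I_n^j)}\ge\eta/2 .$$
After normalizing in $H^1$, Proposition 6 gives $c=c(E)>0$, scales $N_n^j\le2K_n$, points $p_n^j$, and intervals
$$[t_n^j,\ t_n^j+c(N_n^j)^{-2}]\subset I_n^j$$
on which $e^{i(t-\tau_n^j)\Delta}u_n(\tau_n^j)$ satisfies (4.2). Since $c(N_n^j)^{-2}\le T_n\to0$, the sequence $(N_n^j,t_n^j,p_n^j)$ is a frame.

Let $U^j$ be the limit of $u_n$ in this frame. Let $\mathcal I^j\supset[0,c]$ be the limit of the intervals $(N_n^j)^2(I_n^j-t_n^j)$, and let $s_j\in[-\infty,0]$ be its left endpoint. By Lemma 10, (4.2) passes to the limit as
$$\|e^{is\Delta}(U^j)^\flat(s_j)\|_{L^2(B(0,1/c))}\ge c\qquad(0\le s\le c).$$
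Hölder's inequality and the second bound in (2.3) give
$$\|U^j\|_{L^6(\mathcal I^j\times\mathbb R^4)}\gtrsim_E1. \tag{6.2}$$

Along a subsequence, any two of the $m$ frames are orthogonal or equivalent. Choose one representative $\alpha$ from each equivalence class. For equivalent frames, the changes of rescaled coordinates converge along a subsequence to a composition of a translation, a parabolic dilation and an orthogonal map.

So each $U^j$ in the class of $\alpha$ is the image of $U^\alpha$ under a symmetry of the Euclidean equation. These symmetries preserve the $L^6_{s,z}$ norm. In the frame $\alpha$, the intervals $\mathcal I^j$ of the class have disjoint interiors, because the $I_n^j$ do. Thus (6.2) gives
$$m\lesssim_E\sum_\alpha\|U^\alpha\|_{L^6(\mathbb R^5)}^6 .$$
Lemma 10 with $\tau_n=0$ shows that $\phi^\alpha=(U^\alpha)^\flat(s_0)$ for some $s_0\in[-\infty,0]$. By Theorem D and the first bound in (2.3), $\|U^\alpha\|_6^6\lesssim_E\|\nabla\phi^\alpha\|_2^2$. Lemma 11 now gives $m\le C(E)$. ∎

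## 7. Proof of Theorem 1

By time reversal it suffices to consider $t\ge0$. Smooth data have unique maximal smooth solutions, since $H^k(X)$ is an algebra for $k\ge3$. The tame estimate $\||u|^2u\|_{H^k}\lesssim\|u\|_\infty^2\|u\|_{H^k}$ and the first bound in (5.1) show that such a solution continues as long as its $H^2$ norm stays bounded.

The equation also gives
$$\|\Delta u\|_2\le\|\partial_tu\|_2\lesssim_E\|u\|_{H^2}. \tag{7.1}$$
The first inequality holds because $\operatorname{Re}\langle-\Delta u,|u|^2u\rangle\ge0$. The second holds because $\|u\|_6^3\lesssim\|u\|_{H^1}^2\|u\|_{H^2}$.

**Step 1: one logarithmic time step.** We claim that there are $C_1\ge2$ and $c_1>0$, depending only on $E$, with the following property. Let $u_0,v_0$ be smooth, with $\mathcal E\le E$ and $H^2$ norms at most $\Lambda$, where $\Lambda\ge2$. Then the solutions exist on $[0,c_1/\log\Lambda]$, and there
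$$\|u(t)\|_{H^2},\|v(t)\|_{H^2}\le C_1\Lambda,\qquad\|u(t)-v(t)\|_2\le C_1\|u_0-v_0\|_2. \tag{7.2}$$

On any interval $[0,T]$ to which Theorem 9 applies, Lemma 8 and (7.1) give (7.2) with a constant $C_1(E)$ independent of $K$. Let $K$ be the least dyadic number exceeding $\max(K_0,(2C_1\Lambda)^{100})$. Then $\log K\lesssim_E\log\Lambda$. For small $c_1$, Theorem 9 therefore applies up to time $c_1/\log\Lambda$, as long as the $H^2$ norms stay below $2C_1\Lambda$. A continuity argument proves the claim.

**Step 2: a time independent of $\Lambda$.** Iterate Step 1 a total of $\lceil\log\Lambda/(4\log C_1)\rceil$ times. Each step starts with $H^2$ norms at most $\Lambda^{5/4}$, so it lasts at least $4c_1/(5\log\Lambda)$. The solutions therefore exist up to
$$T_*=c_1/(5\log C_1),$$
which depends only on $E$. Conservation of $\mathcal E$ now proves (a). The same iteration gives
$$\sup_{[0,T_*]}\|u-v\|_2\le C_1\Lambda^{1/4}\|u_0-v_0\|_2. \tag{7.3}$$

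**Step 3: Hölder continuity.** Let $u_0,v_0$ be smooth, with $H^1$ norms at most $B$. Let $u^N$ be the solution with datum $\Pi_{\le N}u_0$. These data have energies bounded in terms of $B$, and $H^2$ norms $O_B(N)$. By (7.3), on an interval $[0,T_*(B)]$,
$$\|u^{2N}-u^N\|_2\lesssim_BN^{1/4}N^{-1}.$$
Also $u^N\to u$ in $L^2$, by (7.3) with $\Lambda\sim2+\|u_0\|_{H^2}$. Summation gives $\|u-u^N\|_2\lesssim_BN^{-3/4}$, and likewise for $v$. One more use of (7.3) yields
$$\|u(t)-v(t)\|_2\lesssim_BN^{-3/4}+N^{1/4}\|u_0-v_0\|_2 .$$
Optimizing in $N$ gives $\|u(t)-v(t)\|_2\lesssim_B\|u_0-v_0\|_2^{3/4}$. Conservation of $\mathcal E$ allows us to iterate this bound, which proves (c) for smooth data.

**Step 4: the flow on $H^1$.** Given $u_0\in H^1$, choose smooth $u_{0,n}\to u_0$ in $H^1$. By Step 3, the solutions converge in $C([-T,T];L^2)$ for every $T$. The limit $u(t)=\Phi_tu_0$ does not depend on the approximating sequence, and (c) passes to the limit.

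The convergence also holds in $C([-T,T];L^3)$, and weakly in $H^1$ at each time. Hence $u$ solves (1.1), conserves mass, and satisfies $\mathcal E(\Phi_tu_0)\le\mathcal E(u_0)$.

By (c), the group law passes to the limit. Applying the energy inequality to $\Phi_{-t}$ then gives $\mathcal E(\Phi_tu_0)=\mathcal E(u_0)$.

Finally, let $t_n\to t$ and $f_n\to f$ in $H^1$. Then $\Phi_{t_n}f_n\to\Phi_tf$ in $L^2$ and weakly in $H^1$, and the values of $\mathcal E$ converge. Each term of $\mathcal E$ is weakly lower semicontinuous, so each term converges. The convergence is therefore strong in $H^1$. Thus $\Phi$ is continuous, and it is the only continuous extension because smooth functions are dense. This proves (b). ∎
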